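\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathcal{B}}
\newcommand\N{\mathcal{N}}
\newcommand\Q{\mathcal{Q}}
\newcommand\g{\mathfrak{g}}
\newcommand\up[1]{\lceil #1\rceil}
\newcommand\down[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Totally nonnegative spaces for Coxeter groups]{Totally nonnegative spaces for arbitrary Coxeter groups}
\author{Claude}
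\date{Autonomous unpublished manuscript}

\begin{abstract}
Bj\"orner asked in 1984 for naturally occurring regular CW complexes whose face posets are the intervals of Bruhat order. Total positivity supplies them for Weyl groups of Kac--Moody groups. This paper supplies them for every Coxeter group. We attach to each Coxeter group a monoid over the tropical semifield with the factorization properties of Lusztig's totally nonnegative monoid. We prove the Fomin--Shapiro Conjecture for all of its Bruhat intervals and the regularity theorem for all of its partial flag spaces.

We also show that such a monoid exists with ordinary addition in place of tropical addition if and only if the Coxeter group has no parabolic subgroup of type $H_3$. Here the new braid relations come from Gaussian quadrature, and the obstruction comes from Hilbert's fifth problem.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

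Let $W$ be a Coxeter group, finite or infinite, with simple reflections $s_i$ indexed by a finite set $I$. Let $m_{ij}$ be the order of $s_is_j$. Bj\"orner \cite{Bj} deduced from the shellability theorem of \cite{BW} that each Bruhat interval $(v,w]$ of $W$ is the face poset of a regular CW ball. His balls are assembled from the posets themselves, and he asked for a natural geometric construction. For Weyl groups, Fomin and Shapiro \cite{FS} conjectured that the links of cells in Lusztig's totally nonnegative monoid $U_{\ge0}$ provide one. Their proposal has been carried out by Hersh \cite{He} and by Galashin, Karp and Lam \cite{GKL}, and for Kac--Moody groups by Bao and He \cite{BH24}.

Each of these results starts from an algebraic group or a Kac--Moody group, and so requires $m_{ij}\in\{2,3,4,6,\infty\}$ for $i\ne j$. This excludes $H_3$, $H_4$, almost all dihedral groups and almost all hyperbolic triangle groups. The purpose of the present paper is to remove that restriction.

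Our starting point is the paper of Davis, Hersh and Miller \cite{DHM}. It studies $U_{\ge0}$ through the relations among its generators $x_i(t)$, that is, through the fibers of the maps
$$f_Q:\R_{\ge0}^d\to U_{\ge 0},\qquad f_Q(t_1,\dots,t_d)=x_{i_1}(t_1)\cdots x_{i_d}(t_d)$$
given by words $Q=(i_1,\dots,i_d)$. The arguments there use the ambient group mostly by way of a few properties established by Lusztig in \cite{Lu94}. We turn those properties into a definition. Let $\oplus$ be either of the operations $+$ and $\max$ on $\R_{\ge0}$.

\begin{defn}\label{d:lusztig}
A \emph{Lusztig monoid} for $W$ is a monoid $U$ generated by elements $x_i(t)$, for $i\in I$ and $t\in\R_{\ge0}$, with the following properties.
\begin{enumerate}
\item[(L1)] $x_i(0)=1$ and $x_i(a)x_i(b)=x_i(a\oplus b)$.
\item[(L2)] $U$ is a disjoint union of subsets $U(w)$ for $w\in W$, and $f_Q$ maps $\R_{>0}^d$ bijectively onto $U(w)$ whenever $Q$ is a reduced word for $w$.
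\item[(L3)] For each $i$ there is a homomorphism $\chi_i:U\to(\R_{\ge0},\oplus)$ with $\chi_i(x_i(t))=t$ and $\chi_i(x_j(t))=0$ for $j\neq i$.
\item[(L4)] $U$ is a Hausdorff space and each $f_Q:\R^d_{\ge0}\to U$ is continuous.
\end{enumerate}
We call $U$ \emph{additive} if $\oplus$ is $+$ and \emph{tropical} if $\oplus$ is $\max$. We write $\chi=\bigoplus_i\chi_i$, so that $\chi(f_Q(t))=t_1\oplus\cdots\oplus t_d$. The \emph{link of the identity} is $\chi^{-1}(1)$.
\end{defn}

\begin{example}
Lusztig's $U_{\ge0}$ is an additive Lusztig monoid. When $m_{ij}=3$ it satisfies
\begin{equation}\label{e:A2}
x_i(a)\,x_j(b)\,x_i(c)=x_j\Big(\frac{bc}{a\oplus c}\Big)\,x_i(a\oplus c)\,x_j\Big(\frac{ab}{a\oplus c}\Big)\qquad(a,b,c>0).
\end{equation}
This relation involves no subtraction, so it also makes sense for $\oplus=\max$.
\end{example}

\subsection{Main results}

Let $T(W)$ be the monoid with generators $x_i(t)$, the relations (L1) for $\oplus=\max$, and the following braid relations. If $m_{ij}=2$, then $x_i(a)$ commutes with $x_j(b)$. If $m_{ij}=3$, then \eqref{e:A2} holds. This already defines $T(W)$ in simply laced types. If $4\le m=m_{ij}<\infty$, put
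\begin{equation}\label{e:fold}
[r]=\frac{\sin(r\pi/m)}{\sin(\pi/m)},\qquad
\xi_i(t)=\prod_{r\text{ odd}}x_r(t^{[r]}),\qquad
\xi_j(t)=\prod_{r\text{ even}}x_r(t^{[r]}),
\end{equation}
where $1\le r\le m-1$ and the products are taken in $T(A_{m-1})$. We impose
$$x_i(a_1)x_j(a_2)x_i(a_3)\cdots=x_j(b_1)x_i(b_2)x_j(b_3)\cdots,$$
with $m$ factors on each side and all parameters positive, whenever the same equation holds for $\xi_i$ and $\xi_j$. We will see that it does not matter which of $i,j$ is assigned the odd indices.

Let $*$ denote the Demazure product on $W$. Let $\B\subset T(W)$ be the submonoid generated by the $x_i(t)$ with $0\le t\le1$.

\begin{ThmA}
For every Coxeter group $W$, the monoid $T(W)$ is a tropical Lusztig monoid. For each $\rho>0$ it has an automorphism $u\mapsto u^{(\rho)}$ sending $x_i(t)$ to $x_i(t^\rho)$. There are homomorphisms $u\mapsto\down u$ and $u\mapsto\up u$ from $\B$ to $(W,*)$, obtained by rounding all parameters down, respectively up, and then replacing $x_i(1)$ by $s_i$.
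\end{ThmA}

Theorem A is proven in Section~\ref{s:tropical}. For $v\le w$, put
$$R_{v,w}=\{u\in\B\mid \down u=v,\ \up u=w\},\qquad
X_{v,w}=\{u\in\B\mid \down u\ge v,\ \up u\le w\}.$$
The group $\R_{>0}$ acts on each of these sets by $u\mapsto u^{(\rho)}$. For $v<w$, define the \emph{link} $L_{v,w}$ to be the orbit space
$$L_{v,w}=\Big(\bigcup_{v<y\le w}R_{v,y}\Big)\Big/\,\R_{>0}.$$
The next result is our answer to Bj\"orner's question.

\begin{ThmB}
For every Coxeter group $W$ and all $v<w$ in $W$, the link $L_{v,w}$ is a regular CW complex homeomorphic to a closed ball of dimension $\ell(w)-\ell(v)-1$. Its cells are the sets $R_{v,y}/\R_{>0}$, and its face poset is the Bruhat interval $(v,w]$.
\end{ThmB}

The monoid $\B$ plays the role of the totally nonnegative flag variety. For $J\subseteq I$, let $\pi:\B\to\B^J$ be the quotient by the equivalence relation generated by $u\sim u\,x_j(t)$ for $j\in J$ and $0\le t\le 1$. Let $W_J$ be the parabolic subgroup given by $J$, and let $W^J$ be the set of minimal representatives for $W/W_J$.

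\begin{ThmC}
For every Coxeter group $W$ and every $J\subseteq I$, the sets $\pi(R_{v,w})$ with $w\in W^J$ and $v\le w$ are the cells of a regular CW decomposition of $\B^J$. The cell $\pi(R_{v,w})$ has dimension $\ell(w)-\ell(v)$. Its closure contains the cell $\pi(R_{y,x})$ if and only if $v\le yz\le xz\le w$ for some $z\in W_J$.
\end{ThmC}

Theorems B and C are proven in Section~\ref{s:regular}. For a Weyl group, the order in Theorem C is Rietsch's closure order \cite{Ri} on the cells of $(G/P_J)_{\ge0}$. By \cite{GKL}, the space $\B^J$ is then homeomorphic to $(G/P_J)_{\ge0}$, cell by cell.

Our last theorem says exactly when tropical addition can be avoided.

\begin{ThmD}
A Coxeter group $W$ has an additive Lusztig monoid if and only if no three of its simple reflections generate a group of type $H_3$. In any Lusztig monoid, the part of the link of the identity lying in $\bigcup_{y\le w}U(y)$, for $w\ne e$, is a regular CW ball with face poset $(e,w]$.
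\end{ThmD}

Theorem D is proven in Theorems~\ref{t:identity}, \ref{t:additive} and~\ref{t:H3}. For example, the $(2,3,7)$ triangle group has an additive Lusztig monoid, although it is not the Weyl group of any Kac--Moody group. On the other hand, $T(H_3)$ and $T(H_4)$ have no additive counterparts, even with braid relations that are merely continuous.

\subsection{Two illustrative examples}

Take $W=S_3$, $v=s_1$ and $w=s_1s_2s_1$. Then $X_{v,w}$ consists of the products $x_1(a)x_2(b)x_1(c)$ with $\max(a,c)=1$ and $0\le b\le 1$. It is the image of two square faces of the cube $[0,1]^3$, one for each occurrence of $s_1$ in the word $(1,2,1)$. The map collapses the arc $\{b=0\}$ to the point $x_1(1)$, and the coordinates $(ab,bc)$ identify $X_{v,w}$ with a square. The link $L_{v,w}$ is the arc formed by the orbits that tend to the corner $x_1(1)$ as $\rho\to\infty$. Its endpoints are indexed by $s_1s_2$ and $s_2s_1$.

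For an additive example with $m_{ij}=5$, read $x_i(t)$ as ``walk a distance $t$'' and $x_j(t)$ as ``put down a mass $t$''. Declare two products equal if they walk the same total distance and the resulting measures integrate all cubic polynomials alike. Simpson's rule and the two-point Gauss rule on $[0,6]$ then give the braid relation
$$x_j(1)\,x_i(3)\,x_j(4)\,x_i(3)\,x_j(1)=x_i(3-\sqrt3)\,x_j(3)\,x_i(2\sqrt3)\,x_j(3)\,x_i(3-\sqrt3).$$

\subsection{Related prior work}

Regularity of $(G/P)_{\ge0}$ was conjectured by Williams \cite{Wi} and proven in \cite{GKL}. It was extended to Kac--Moody groups in \cite{BH24}; see also the recent work of He and Xie \cite{HX} on twisted flag varieties. For general Coxeter groups, Gao and Gui \cite{GG} recently realized by convex polytopes those Bruhat intervals that are lattices. We know of no earlier geometric construction that covers all intervals in all Coxeter groups.

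Lusztig defined his monoids over any semifield by generators and relations \cite{Lu20}, and for simply laced $W$ our $T(W)$ is his monoid over the tropical semifield. The closest precedent for Theorem A in other types is the theory of continuous crystals of Biane, Bougerol and O'Connell \cite{BBO}. It includes piecewise linear changes of string coordinates for all dihedral groups, and the operators \eqref{e:foldedE} below are relatives of its Pitman transforms. The embeddings $I_2(m)\subset A_{m-1}$ and $H_3\subset D_6$ that we use are classical; see \cite{Lu83,Shc}. The reduction to rank three follows Tits \cite{Ti81} and the construction of buildings by Ronan and Tits \cite{RT}. Theorem D may be compared with Tits' theorem that there is no thick building of type $H_3$ \cite{Ti77}.

The idea of proving regularity by controlling the fibers of $f_Q$ and then approximating by homeomorphisms is due to Davis, Hersh and Miller \cite[Section 5]{DHM}. The connection between these fibers and subword complexes comes from \cite{AH,DHM}. The homeomorphisms produced in this way are topological, and we make no claim that they are piecewise linear.

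\subsection{Brief layout of the paper}

Section~\ref{s:background} states the results that we quote. Section~\ref{s:gluing} reduces the construction of Lusztig monoids to finite groups of rank at most three. Section~\ref{s:tropical} constructs the tropical monoids, and Section~\ref{s:regular} proves the regularity theorems. Section~\ref{s:additive}, which is independent of Sections~\ref{s:tropical} and~\ref{s:regular}, decides when additive monoids exist.

\section{Background}\label{s:background}

\subsection{Regular CW complexes and cell-like maps}

A finite partition of a Hausdorff space is a \emph{regular CW decomposition} if each part is the interior of an embedded closed ball whose boundary is a union of parts of smaller dimension. Such a space is homeomorphic to the order complex of its face poset. Our face posets omit the empty cell, and we regard the empty set as a sphere of dimension $-1$.

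A nonempty compact metric space is \emph{cell-like} if it has the shape of a point, meaning that every map from it to a CW complex is null-homotopic. Contractible compact metric spaces are cell-like. A map of compact metric spaces is \emph{cell-like} if the preimage of every point is cell-like.

\begin{thm}\label{t:CE}\
\begin{enumerate}[(a)]
\item A cell-like map between finite-dimensional compact metric spaces preserves shape. In particular, if its target is cell-like then so is its source.
\item A cell-like map between closed topological manifolds of the same dimension is a uniform limit of homeomorphisms.
\item A cell-like map $S^{n-1}\to S^{n-1}$ extends to a map $B^n\to B^n$ that restricts to a homeomorphism of the interior.
\end{enumerate}
\end{thm}

Part (a) is due to Sher \cite{Sh}. Part (b) is the approximation theorem of Armentrout, Siebenmann and Quinn \cite{Ar,Si,Qu}; we need it only when the source is a sphere. Part (c) is \cite[Theorem 5.1]{DHM}. It is stated there for contractible fibers, but the proof uses that hypothesis only in order to apply (b).

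\begin{cor}[cf.\ {\cite[Corollary 5.2]{DHM}}]\label{c:ball}
Let $n\ge1$ and let $g:B^n\to X$ be a continuous surjection onto a Hausdorff space. Suppose that
\begin{enumerate}[(i)]
\item every fiber of $g$ is cell-like,
\item every fiber that meets the interior of $B^n$ is a single point, and
\item $g(S^{n-1})$ is a closed topological manifold of dimension $n-1$.
\end{enumerate}
Then $X$ is a closed $n$-ball with boundary $g(S^{n-1})$.
\end{cor}

\begin{proof}
By Theorem~\ref{t:CE}(b) there is a homeomorphism $h:g(S^{n-1})\to S^{n-1}$. Extend $h\circ g|_{S^{n-1}}$ to $F:B^n\to B^n$ as in Theorem~\ref{t:CE}(c). The quotient maps $F$ and $g$ have the same fibers, so they induce a homeomorphism $X\to B^n$ extending $h$.
\end{proof}

\subsection{Coxeter groups, Bruhat order and subword complexes}

See \cite{BB} for the basic theory. The \emph{Demazure product} $*$ is the associative product on $W$ with $s_i*w=\max(w,s_iw)$. It preserves Bruhat order in each variable. We write $\delta(Q)=s_{i_1}*\cdots*s_{i_d}$ for $Q=(i_1,\dots,i_d)$. Then $\delta(Q)\ge v$ if and only if $Q$ contains a reduced word for $v$. The lifting property of Bruhat order can be written as
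\begin{equation}\label{e:lift}
v\le s_i*z\iff \min(v,s_iv)\le z .
\end{equation}
If $J$ is a set of left descents of $w$, then $W_J$ is finite, and $w$ has a reduced word beginning with any prescribed reduced word for the longest element of $W_J$.

We need the following fact \cite[Ch.~V, \S6, Exercise 2]{Bo}. Let $W$ be finite and irreducible with Coxeter number $h$, and split its diagram into two classes of pairwise nonadjacent nodes. Listing the two classes alternately, $h$ times in all, gives a reduced word for the longest element $w_0$. We call it a \emph{bipartite word}.

\begin{thm}\label{t:spheres}
Let $v<w$ in a Coxeter group, and put $n=\ell(w)-\ell(v)$.
\begin{enumerate}[(a)]
\item \textup{\cite{BW}} The order complex of the open interval $(v,w)$ is a sphere of dimension $n-2$.
\item \textup{\cite{Wa}} The poset of nonempty proper closed subintervals of $[v,w]$, ordered by inclusion, has order complex homeomorphic to the suspension of that sphere.
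\end{enumerate}
\end{thm}

We identify a subword $P$ of $Q$ with its set of positions. The \emph{subword complex} $\Delta(Q,v)$ is the simplicial complex whose faces are the sets $Q\smallsetminus P$ with $\delta(P)\ge v$.

\begin{thm}[{\cite[Theorems 2.5 and 3.7, Corollary 3.8]{KM}}]\label{t:KM}
If $\delta(Q)>v$, then $\Delta(Q,v)$ is a shellable ball, hence a PL ball, of dimension $|Q|-\ell(v)-1$. A face $Q\smallsetminus P$ lies in its boundary if and only if $\delta(P)>v$.
\end{thm}

The next theorem is used only for Theorem C with $J\ne\varnothing$. Given a Coxeter group $\widetilde W$ and a set $K$ of simple reflections, write each $\sigma\in\widetilde W$ as $\sigma^K\sigma_K$ with $\sigma^K\in\widetilde W^K$ and $\sigma_K\in\widetilde W_K$. The \emph{$K$-twisted Bruhat order} has $\sigma\le^K\tau$ if and only if there is $z\in\widetilde W_K$ with $\sigma^Kz\le\tau^K$ and $\tau_K\le z^{-1}\sigma_K$.

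\begin{thm}[\cite{Dy}; see \cite{CD,BH21} for this description of the order]\label{t:dyer}
The relation $\le^K$ is a partial order, graded by $\ell(\sigma^K)-\ell(\sigma_K)$. Its intervals are finite, thin and shellable. Thus an open interval of length $n$ has order complex a sphere of dimension $n-2$.
\end{thm}

\subsection{Total positivity and tropicalization}\label{ss:tp}

Let $F$ be a subtraction-free rational expression. Its \emph{tropicalization} is obtained by replacing $+$ with $\max$ and positive constants with $1$. It equals $\lim_{\rho\to\infty}F(t_1^\rho,\dots,t_d^\rho)^{1/\rho}$. Hence identities between subtraction-free maps on positive reals survive tropicalization.

In $GL_m(\R)$, let $x_r(a)=1+aE_{r,r+1}$ and let $y_r(a)$ be its transpose. Let $U_{>0}=U(w_0)$ be the top cell of Lusztig's monoid, let $B^-$ be the group of lower triangular matrices, and let $\dot w_0$ be the permutation matrix of $w_0$. Let $\theta$ be the involutive automorphism of $GL_m(\R)$ that exchanges $x_r(a)$ with $y_r(a)$ and inverts diagonal matrices.

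\begin{thm}[{\cite[Theorem 8.7]{Lu94}, \cite[Theorem 1.4]{BFZ}}]\label{t:phi}
For each $u\in U_{>0}$ there is a unique $\phi(u)\in U_{>0}$ with $\phi(u)B^-=\theta(u)\dot w_0B^-$. In the coordinates given by reduced words for $w_0$, the map $\phi$ is subtraction-free.
\end{thm}

The second assertion follows from the Chamber Ansatz, which expresses the coordinates of $\phi(u)$ as Laurent monomials in minors of $\theta(u)$. These minors are polynomials with nonnegative coefficients in the coordinates of $u$.

\subsection{Principal representations of moments}

The \emph{index} of a finitely supported nonnegative measure on $[0,L]$, where $L>0$, is the number of its atoms at the endpoints plus twice the number of its other atoms. The following theorem goes back to Markov and Krein.

\begin{thm}[{\cite[Chapter II, \S\S2--3]{KS}}]\label{t:moments}
Fix $n\ge0$, and consider the moments of degrees $0,\dots,n$ of nonnegative measures on $[0,L]$. A measure of index at most $n$ is the only measure with its moments. Every other moment vector belongs to exactly two measures of index $n+1$, and exactly one of these two has an atom at $L$.
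\end{thm}

\section{Gluing Lusztig monoids from dihedral pieces}\label{s:gluing}

We first record what the axioms give immediately. For $u$ in a Lusztig monoid, write $\up u=w$ if $u\in U(w)$.

\begin{lemma}\label{l:basic}
Let $U$ be a Lusztig monoid.
\begin{enumerate}[(a)]
\item For each $i$, every $u\in U$ can be written uniquely as $x_i(a)u_0$ with $a\ge0$ and $s_i\up{u_0}>\up{u_0}$.
\item The map $u\mapsto\up u$ is a homomorphism to $(W,*)$. The image of $f_Q$ is $\{u\mid\up u\le\delta(Q)\}$.
\item The fibers of $f_Q$ are compact. If $Q$ and $Q'$ are reduced words for the same element, then $f_{Q'}^{-1}\circ f_Q$ is a homeomorphism of $\R^d_{>0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $s_i\up u>\up u$, then (L2) forces $a=0$. Otherwise it forces $a>0$ and $\up{u_0}=s_i\up u$, and we apply (L2) to a reduced word for $\up u$ beginning with $i$. This proves (a). By (a) and (L1), $\up{x_i(t)u}=s_i*\up u$ for $t>0$. Together with the subword property this gives (b). The sets $\{\chi\circ f_Q\le c\}$ are compact, so fibers are compact. Finally, suppose that $f_Q(t^{(k)})=f_{Q'}(t'^{(k)})$ and $t^{(k)}\to t\in\R_{>0}^d$. Then the sequence $t'^{(k)}$ is bounded. Each of its limit points $t'$ satisfies $f_{Q'}(t')=f_Q(t)$, which determines $t'$.
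\end{proof}

Now fix $\oplus$. Suppose we are given a Lusztig monoid $U_{ij}$ for each finite dihedral subgroup $W_{\{i,j\}}$. By (L2) for the longest element, $U_{ij}$ determines a bijection of $\R_{>0}^{m_{ij}}$ and a corresponding family of braid relations. Thus each braid move between reduced words of $W$ induces a bijection between their sets of positive parameters. Call $w$ \emph{coherent} if every closed path of braid moves on reduced words for $w$ induces the identity.

\begin{prop}\label{p:glue}
Suppose that the longest element of each finite subgroup $W_{\{i,j,k\}}$ of rank three is coherent. Then the monoid $U$ presented by \textup{(L1)} and the braid relations of the $U_{ij}$ is a Lusztig monoid for $W$.
\end{prop}

\begin{proof}
\emph{Step 1: every $w\in W$ is coherent.} We use induction on $\ell(w)$. Let $i$ be a left descent of $w$. Since $s_iw$ is coherent, the moves that avoid the first letter identify the parameter sets of all reduced words for $w$ beginning with $i$ with a single set $\N_i$. Any other move acts on the first $m_{ij}$ letters, for two left descents $i$ and $j$, and induces a bijection $\N_i\to\N_j$. This bijection does not depend on the remaining letters of the word, because moves in disjoint positions commute. Its inverse is the bijection $\N_j\to\N_i$.

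Given three left descents $i,j,k$, we may compute the composite $\N_i\to\N_j\to\N_k\to\N_i$ using only words that consist of a reduced word for the longest element of $W_{\{i,j,k\}}$ followed by one fixed word. By hypothesis this composite is the identity. Hence $w$ is coherent.

\emph{Step 2: normal forms.} By Step 1, the parameter sets of all reduced words for $w$ are canonically identified with one set $\N(w)$. Put $\N=\bigsqcup_w\N(w)$. If $s_iw<w$, then $\N(w)=\R_{>0}\times\N(s_iw)$. For $t>0$, define an operator $\lambda_i(t)$ on $\N$ as follows. If $s_iw>w$, it sends $\nu\in\N(w)$ to $(t,\nu)\in\N(s_iw)$. If $s_iw<w$, it sends $(a,\nu)\in\N(w)$ to $(t\oplus a,\nu)$. Let $\lambda_i(0)$ be the identity.

These operators satisfy (L1). If $m_{ij}<\infty$, concatenation gives a bijection
$$U_{ij}\times\bigsqcup_{y}\N(y)\to\N,$$
where $y$ runs over the elements with $s_iy>y$ and $s_jy>y$. Under it, $\lambda_i(t)$ and $\lambda_j(t)$ act by left multiplication on $U_{ij}$. So the operators satisfy the braid relations, and $U$ acts on $\N$.

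For $Q$ reduced and $t$ positive, $f_Q(t)$ sends the point $\N(e)$ to the class of $(Q,t)$. Moreover, the rules defining $\lambda_i(t)$ are consequences of the relations of $U$, so every element of $U$ has this form. This proves (L2). Property (L3) holds because it holds in each $U_{ij}$. The same reduction to normal form shows that every equation valid in $U_{ij}$ is valid in $U$.

\emph{Step 3: topology.} We claim that for any words $Q$ and $Q'$, the set
$$\Gamma=\{(t,t')\mid f_Q(t)=f_{Q'}(t')\}\subseteq\R_{\ge0}^{|Q|}\times\R_{\ge0}^{|Q'|}$$
is closed. Consider the following operations on words with nonnegative parameters: delete a letter with parameter $0$; merge two equal adjacent letters by (L1); replace $m_{ij}$ alternating letters by the opposite alternation, with parameters giving the same element of $U_{ij}$. Each operation is valid in $U$. Each defines a closed relation between parameter spaces, since $U_{ij}$ is Hausdorff.

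A sequence of such operations carries $(Q,t)$ to any chosen reduced word for $\up{f_Q(t)}$. The types and positions of the operations can be chosen to depend only on the support of $t$. So $\Gamma$ is a finite union of composites of these relations and their inverses. In such a composite, all intermediate parameters are at most $t_1\oplus\cdots\oplus t_{|Q|}$. Hence the composite is closed, which proves the claim.

Let $K_n=\{u\mid \ell(\up u)\le n,\ \chi(u)\le n\}$. This is the quotient of the compact space of pairs $(Q,t)$ with $|Q|\le n$ and $\bigoplus t_k\le n$ by a closed equivalence relation. It is therefore compact and Hausdorff, and $K_n\to K_{n+1}$ is a closed embedding. The direct limit topology on $U=\bigcup K_n$ satisfies (L4).
\end{proof}

\begin{remark}\label{r:test}
To prove that $w$ is coherent, it is enough to find elements of some monoid that satisfy the given braid relations, such that $f_Q$ is injective on positive parameters for one reduced word $Q$ of $w$. We always take the relations for $m_{ij}=2$ to be commutation. The product $U_{ij}\times(\R_{\ge0},\oplus)$ then handles every reducible group of rank three. Only the types $A_3$, $B_3$ and $H_3$ remain to be checked.
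\end{remark}

\section{The tropical monoid of a Coxeter group}\label{s:tropical}

Throughout this section $\oplus=\max$. We treat simply laced groups, then dihedral groups, and then the general case.

\begin{lemma}\label{l:simply}
Theorem A holds when all $m_{ij}$ are at most $3$.
\end{lemma}

\begin{proof}
For type $A_2$, represent $x_1(t)$ by the pair $(1+tE_{12},\,1+tE_{23})$ and $x_2(t)$ by the pair $(1+tE_{23},\,1+tE_{12})$ of $3\times3$ matrices over the semiring $(\R_{\ge0},\max,\times)$. The entries of $x_1(a)x_2(b)x_1(c)$ above the diagonal are $\max(a,c)$, $b$, $ab$ and $bc$. It follows that these pairs generate a Lusztig monoid with braid relation \eqref{e:A2}. The longest element of $A_3$ is coherent for $\oplus=+$ by Lusztig's theorem for $GL_4$, and hence for $\oplus=\max$ by tropicalization. So Proposition~\ref{p:glue} applies. The relations are invariant under $t\mapsto t^\rho$, and rounding up is the homomorphism of Lemma~\ref{l:basic}(b).

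The relations preserve $\chi$, so they never lead out of $\B=\{\chi\le1\}$. It remains to see that they are compatible with rounding down. Only \eqref{e:A2} needs checking. Suppose first that $\max(a,c)<1$. Then both sides round down to $s_j$ if $b=1$, and to $e$ if $b<1$. Suppose next that $\max(a,c)=1$, so that the parameters on the right are $(bc,1,ab)$. If $b<1$, both sides round down to $s_i$. If $b=1$, both sides round down to $s_is_j$, $s_js_i$ or $s_is_js_i$, according as $c<1$, $a<1$ or $a=c=1$.
\end{proof}

\subsection{Dihedral groups}

Fix $m\ge3$, and let $\Omega$ be the top cell of $T(A_{m-1})$. By Theorem~\ref{t:phi}, the map $\phi$ tropicalizes to a map $\Omega\to\Omega$, which we also call $\phi$. For $\varepsilon>0$, let $z_\varepsilon\in\Omega$ be the element in which every letter $r$ has parameter $\varepsilon^{[r]}$, with $[r]$ as in \eqref{e:fold}. It does not depend on the choice of reduced word, because \eqref{e:A2} sends $(a,b,a)$ to $(b,a,b)$.

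\begin{lemma}\label{l:phi}
The map $\phi$ is an involution of $\Omega$, and $\phi(z_\varepsilon)=z_{1/\varepsilon}$. For $c>0$ and $u\in\Omega$ we have $\phi(x_r(c)u)=\mathsf E_r(c)\phi(u)$, where $\mathsf E_r(c)$ acts as follows on the coordinates $a_k$ given by any reduced word $(r_1,r_2,\dots)$ for $w_0$:
$$a_k\longmapsto\begin{cases}a_k/(P_{k-1}P_k)&\text{if }r_k=r,\\ a_kP_k&\text{if }r_k=r\pm1,\\ a_k&\text{otherwise.}\end{cases}$$
Here $P_k=\max\big(\{1\}\cup\{ca_l\mid l\le k,\ r_l=r\}\big)$.
\end{lemma}

\begin{proof}
We compute in $GL_m(\R)$ and then tropicalize. Apply $\theta$ to the equation defining $\phi$, and multiply on the right by $\dot w_0$. This gives $\theta(\phi(u))\dot w_0B^-=uB^-$, so $\phi^2$ is the identity. For positive diagonal $h$, the defining equation gives $\phi(huh^{-1})=h^{-1}\phi(u)h$. Conjugation by $h$ multiplies the parameters of all letters $r$ by a constant, and these constants are arbitrary. Every tropicalized map fixes the point whose coordinates all equal $1$. Hence $\phi(z_\varepsilon)=z_{1/\varepsilon}$.

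The defining equation also gives $\phi(x_r(c)u)B^-=y_r(c)\phi(u)B^-$. Put $P_k=1+c\sum_{l\le k,\,r_l=r}a_l$. Let $b_k\in B^-$ agree with the identity except for the block $\left(\begin{smallmatrix}1/P_k&0\\ c&P_k\end{smallmatrix}\right)$ in rows and columns $r,r+1$. Then $b_0=y_r(c)$, and matrix multiplication gives
$$b_{k-1}\,x_{r_k}(a_k)=x_{r_k}(a_k')\,b_k,$$
where $a_k'$ is given by the formula in the statement.
\end{proof}

The next result is the heart of the construction. It has no counterpart before tropicalization, because it relies on the identity $\max(a,b)^{[r]}=\max(a^{[r]},b^{[r]})$.

\begin{prop}\label{p:dihedral}
The elements $\xi_i(t)$ and $\xi_j(t)$ of \eqref{e:fold} generate a tropical Lusztig monoid for the dihedral group of order $2m$. Its braid relation is unchanged if the roles of odd and even are exchanged in \eqref{e:fold}.
\end{prop}

\begin{proof}
Properties (L1), (L3) and (L4) are inherited from $T(A_{m-1})$, with $\chi_i=\chi_1$ and $\chi_j=\chi_2^{1/[2]}$. The Coxeter number of $A_{m-1}$ is $m$. So an alternating word in $i,j$ of length at most $m$ expands to a prefix of a bipartite word, which is reduced. The two alternating words of length $m$ both expand to words for $w_0$. No other two alternating words give the same element: those with the same first letter expand to words of different lengths, and an element having every simple reflection as a left descent is $w_0$.

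Let $F_i\subset\Omega$ be the set of products $\xi_i(t_1)\xi_j(t_2)\cdots$ of $m$ factors with positive parameters, and define $F_j$ likewise. By the previous paragraph and (L2) for $A_{m-1}$, property (L2) reduces to the equality $F_i=F_j$.

Put $\mathsf E_i(c)=\prod_{r\text{ odd}}\mathsf E_r(c^{[r]})$, and apply this operator to a point $\xi_{i_1}(t_1)\cdots\xi_{i_m}(t_m)$ of $F_i$ or $F_j$. Let
$$p_k=\max\big(\{1\}\cup\{ct_l\mid l\le k,\ i_l=i\}\big).$$
The operators with different odd $r$ do not affect each other's quantities $P$. For the index $r$, this quantity equals $p_k^{[r]}$ at the end of the $k$th factor. Put $\kappa=2\cos(\pi/m)$. Then $[r-1]+[r+1]=\kappa[r]$ and $[0]=[m]=0$. Therefore the result is $\xi_{i_1}(t_1')\cdots\xi_{i_m}(t_m')$, where
\begin{equation}\label{e:foldedE}
t_k'=\begin{cases}t_k/(p_{k-1}p_k)&\text{if }i_k=i,\\ t_k\,p_k^{\kappa}&\text{if }i_k=j.\end{cases}
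\end{equation}
The same formula with $i$ and $j$ exchanged describes $\mathsf E_j(c)=\prod_{r\text{ even}}\mathsf E_r(c^{[r]})$. In particular, all of these operators preserve both $F_i$ and $F_j$.

Now let $u=\xi_{i_1}(t_1)\cdots\xi_{i_m}(t_m)$ lie in $F_i\cup F_j$. For each $r$ there is a reduced word for $w_0$ ending in $r$, so $u\,x_r(a)=u$ for small $a$. Hence $u=uz_\varepsilon$ for small $\varepsilon$, and Lemma~\ref{l:phi} gives
\begin{equation}\label{e:orbit}
\phi(u)=\phi(uz_\varepsilon)=\mathsf E_{i_1}(t_1)\cdots\mathsf E_{i_m}(t_m)\,z_{1/\varepsilon}.
\end{equation}
Since $z_{1/\varepsilon}\in F_i\cap F_j$, this shows that $\phi(F_i\cup F_j)\subseteq F_i\cap F_j$. Applying $\phi$ a second time yields $F_i\cup F_j\subseteq F_i\cap F_j$, as required.

For the last assertion, apply \eqref{e:orbit} with $\phi(u)$ in place of $u$. It shows that every instance of the braid relation arises by applying one sequence of the operators \eqref{e:foldedE} to the two alternating words with all parameters equal to one constant. Conversely, every pair obtained in this way is an instance. This description makes no reference to odd and even.
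\end{proof}

\begin{example}
Let $m=5$, so that $\kappa$ is the golden ratio $\tau$. Applying \eqref{e:foldedE} with $c\ge1$ to the two words with all parameters $1$ gives
$$x_i(c^{-1})\,x_j(c^\tau)\,x_i(c^{-2})\,x_j(c^\tau)\,x_i(c^{-2})=x_j(1)\,x_i(c^{-1})\,x_j(c^\tau)\,x_i(c^{-2})\,x_j(c^\tau).$$
\end{example}

\subsection{The general case}

\begin{proof}[Proof of Theorem A]
We apply Proposition~\ref{p:glue} to the dihedral monoids just constructed. By Remark~\ref{r:test} and Lemma~\ref{l:simply}, it suffices to consider $B_3$ and $H_3$.

For $B_3$, with $m_{12}=3$ and $m_{23}=4$, send the three generators to
$$x_1(t)x_5(t),\qquad x_2(t)x_4(t),\qquad x_3(t^{\sqrt2})$$
in $T(A_5)$. The first and third commute. The first two satisfy \eqref{e:A2}, because they lie in a product of two commuting copies of $T(A_2)$. The last two are the elements \eqref{e:fold} for $m=4$. Both $B_3$ and $A_5$ have Coxeter number $6$, so a bipartite word for $B_3$ expands to a bipartite word for $A_5$. This gives the injectivity required in Remark~\ref{r:test}.

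For $H_3$, with $m_{12}=5$ and $m_{23}=3$, consider the graph with nodes $1,1',2,2',3,3'$ and edges
$$1\,\text{--}\,2',\qquad 2'\,\text{--}\,1',\qquad 1'\,\text{--}\,2,\qquad 2\,\text{--}\,3,\qquad 2'\,\text{--}\,3'.$$
This is the diagram $D_6$. Send the $k$th generator to $x_k(t)x_{k'}(t^\tau)$ in $T(D_6)$. The first and third commute. The last two satisfy \eqref{e:A2}, because that relation is invariant under $t\mapsto t^\tau$. The first two are the elements \eqref{e:fold} for the path $1,2',1',2$, along which the exponents are $1,\tau,\tau,1$. Both $H_3$ and $D_6$ have Coxeter number $10$, so injectivity follows as before.

Thus $T(W)$ is a Lusztig monoid. Its relations are invariant under $t\mapsto t^\rho$ because those of type $A$ are. To see that they are compatible with rounding down, consider the expansion of words in $i,j$ into words for $A_{m-1}$. By the first paragraph of the proof of Proposition~\ref{p:dihedral}, it induces an injective homomorphism for the Demazure products. It commutes with rounding down, since $t^{[r]}=1$ exactly when $t=1$. So the claim follows from Lemma~\ref{l:simply}.
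\end{proof}

\section{Regularity of links and flag spaces}\label{s:regular}

Each proof in this section is an induction using Corollary~\ref{c:ball}. We find a ball mapping onto the closed cell in question and check that the fibers are cell-like. The image of the boundary is a regular CW complex by induction, so its topology can be read from its face poset.

\subsection{Fibers and the link of the identity}

In this subsection $U$ is any Lusztig monoid. The following lemma is the cell-like form of \cite[Conjecture C]{DHM} in this generality. Its proof builds on the analysis of the leftmost parameter in \cite[Section 4]{DHM}.

\begin{lemma}\label{l:fibers}
For every word $Q$, each nonempty fiber of $f_Q:\R_{\ge0}^d\to U$ is cell-like.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $i$ be the first letter of $Q$ and let $Q'$ be the rest. The map $(t_1,t')\mapsto(t_1,f_{Q'}(t'))$ sends a nonempty fiber $f_Q^{-1}(p)$ onto
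$$A=\{(t,u)\mid x_i(t)u=p,\ \up u\le\delta(Q')\}.$$
Its fibers are fibers of $f_{Q'}$, so they are cell-like.

Write $p=x_i(a)p_0$ as in Lemma~\ref{l:basic}(a). By uniqueness, $x_i(t)u=p$ holds exactly when $u=x_i(b)p_0$ and $t\oplus b=a$. Since $A$ is nonempty, $\up{p_0}\le\delta(Q')$. If $s_i\up{p_0}\not\le\delta(Q')$, then $b=0$ and $A$ is a point. Otherwise $A$ is homeomorphic to $\{(t,b)\mid t\oplus b=a\}$, which is an arc or a point. Theorem~\ref{t:CE}(a) now applies.
\end{proof}

\begin{thm}\label{t:identity}
For $w\ne e$, the space $Y_w=\{u\in U\mid\chi(u)=1,\ \up u\le w\}$ is a closed ball of dimension $\ell(w)-1$ with interior $Y_w\cap U(w)$. Hence it is a regular CW complex with face poset $(e,w]$.
\end{thm}

\begin{proof}
Let $Q$ be a reduced word for $w$, of length $d$. The case $d=1$ is clear. The set $\{t\in\R^d_{\ge0}\mid\bigoplus t_k=1\}$ is a $(d-1)$-ball, and $f_Q$ maps it onto $Y_w$ with cell-like fibers. By (L2) and Lemma~\ref{l:basic}(b), the fibers meeting its interior are single points, and its boundary maps onto $\bigcup_{e<y<w}Y_y$. By induction this union is a regular CW complex with face poset $(e,w)$. It is a $(d-2)$-sphere by Theorem~\ref{t:spheres}(a), so Corollary~\ref{c:ball} applies.
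\end{proof}

\subsection{The cells of $\B$}\label{ss:cells}

From now on $U=T(W)$, with the topology from Proposition~\ref{p:glue}. The set $X_{v,v}=R_{v,v}$ is a single point, which we call $x_v$. Fix $v<w$ and a reduced word $Q$ for $w$ of length $d$, and put $n=\ell(w)-\ell(v)$.

We triangulate $[0,1]^d$ as the order complex of the lattice of subwords of $Q$. That is, we write each point uniquely as a convex combination $t=\sum_k\lambda_k\mathbf 1_{P_k}$, with all $\lambda_k>0$, of the indicator vectors of a chain $P_0\subsetneq\cdots\subsetneq P_q$. Here $P_0$ is the set of coordinates equal to $1$, and $P_q$ is the set of nonzero coordinates. Thus
$$\down{f_Q(t)}=\delta(P_0),\qquad\up{f_Q(t)}=\delta(P_q).$$
It follows that $C=f_Q^{-1}(X_{v,w})$ is the order complex of $\{P\mid\delta(P)\ge v\}$. Taking complements identifies $C$ with the cone, with apex $\mathbf 1_Q$, over the barycentric subdivision $\Delta'$ of $\Delta(Q,v)$.

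\begin{thm}\label{t:richardson}
The space $X_{v,w}$ is a closed $n$-ball with interior $R_{v,w}$.
\end{thm}

\begin{proof}
By Theorem~\ref{t:KM}, $C$ is an $n$-ball whose boundary is the union of $\Delta'$ and the cone over $\partial\Delta'$. So a point of $C$ is interior exactly when $P_q=Q$ and $\delta(P_0)=v$. In other words, the interior of $C$ is $f_Q^{-1}(R_{v,w})$. The surjection $f_Q:C\to X_{v,w}$ has cell-like fibers by Lemma~\ref{l:fibers}, and the fibers over $R_{v,w}$ are single points by (L2).

By induction on $n$, the image $X_{v,w}\smallsetminus R_{v,w}$ of the boundary is a regular CW complex. Its face poset consists of the nonempty proper closed subintervals of $[v,w]$. It is an $(n-1)$-sphere by Theorem~\ref{t:spheres}(b), so Corollary~\ref{c:ball} applies.
\end{proof}

\begin{remark}
The fiber $f_Q^{-1}(x_v)$ is the order complex of $\{P\mid\delta(P)=v\}$. This is precisely the interior dual block complex of $\Delta(Q,v)$, which serves in \cite{DHM} as a combinatorial model for the classical fibers.
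\end{remark}

\subsection{Links for all Bruhat intervals}

\begin{proof}[Proof of Theorem B]
We keep the notation of Section~\ref{ss:cells}, and write $t^\rho$ for the coordinatewise power of $t$. It suffices to show that $L_{v,w}$ is a closed $(n-1)$-ball with interior $R_{v,w}/\R_{>0}$. Indeed, for $v<y<w$ the continuous injection $L_{v,y}\to L_{v,w}$ is then an embedding.

\emph{Step 1: a cross-section.} Define $N:C\to[0,1]$ by
$$N(t)=\max_{P:\ \delta(P)>v}\ \min_{k\in P}t_k=\sum_{k:\ \delta(P_k)>v}\lambda_k .$$
The two expressions agree: for $0<c\le1$, each is at least $c$ exactly when the subword $\{k\mid t_k\ge c\}$ has Demazure product greater than $v$. The first expression shows that $N(t^\rho)=N(t)^\rho$. The second shows that $N$ is a simplicial map, and that
$$N(t)=0\iff f_Q(t)=x_v,\qquad N(t)<1\iff\down{f_Q(t)}=v.$$

Thus $\{0<N<1\}$ is the full preimage of $\bigcup_{v<y\le w}R_{v,y}$. It is open in $C$, so $f_Q$ restricts to a quotient map on it. Each orbit $\{t^\rho\}$ in this set meets $\Lambda=N^{-1}(1/2)$ in exactly one point, which depends continuously on $t$. Hence the induced surjection $g:\Lambda\to L_{v,w}$ is a quotient map.

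\emph{Step 2: $L_{v,w}$ is Hausdorff.} Two points $t,t'\in\Lambda$ have the same image under $g$ if and only if $f_Q(t)=f_Q(t'^{\rho})$ for some $\rho>0$. The exponents $\rho$ that occur in this way are bounded above. Otherwise, since $N(t'^\rho)=2^{-\rho}$, passing to a limit would produce $t\in\Lambda$ with $f_Q(t)=x_v$. By symmetry they are also bounded away from $0$. So the equivalence relation defined by $g$ is closed, and $L_{v,w}$ is compact and Hausdorff.

The same bounds show that $\R_{>0}$ acts freely on $\bigcup_{v<y\le w}R_{v,y}$, because each stabilizer is a bounded subgroup. Moving along orbits therefore gives a continuous bijection from the compact set $f_Q^{-1}(p)$ to the fiber of $g$ over the orbit of $p$. So the fibers of $g$ are cell-like, and those over $R_{v,w}/\R_{>0}$ are single points.

\emph{Step 3: $\Lambda$ is a ball.} By Theorem~\ref{t:KM}, the restriction of $N$ to $\Delta'$ is a simplicial map to $[0,1]$ under which the preimage of $1$ is $\partial\Delta'$. Hence $\Delta'\cap\{N\ge1/2\}$ is a regular neighborhood of the boundary of the PL ball $\Delta'$, and so is a collar \cite[Chapter 3]{RS}. It follows that $D=\Delta'\cap\{N\le1/2\}$ is an $(n-1)$-ball with interior $\Delta'\cap\{N<1/2\}$.

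For $t\in\Delta'$ we have $N((1-\lambda)t+\lambda\mathbf 1_Q)=(1-\lambda)N(t)+\lambda$. So projection from the apex is a homeomorphism $\Lambda\to D$, and the interior of $D$ corresponds to $\lambda>0$. Thus $\Lambda$ is an $(n-1)$-ball whose interior consists of its points with all coordinates positive. This interior is $g^{-1}(R_{v,w}/\R_{>0})$.

\emph{Step 4: induction on $n$.} If $n=1$, then $\Lambda$ is a point. For $n>1$, the map $g$ sends $\partial\Lambda$ onto $\bigcup_{v<y<w}L_{v,y}$. By induction this is a regular CW complex with face poset $(v,w)$, so it is an $(n-2)$-sphere by Theorem~\ref{t:spheres}(a). Corollary~\ref{c:ball} completes the proof.
\end{proof}

\subsection{Partial flag spaces}

Fix $J\subseteq I$, and let $\Q^J$ be the set of pairs $(v,w)$ with $w\in W^J$ and $v\le w$. Write $(y,x)\preceq(v,w)$ if $v\le yz$ and $xz\le w$ for some $z\in W_J$. The middle inequality in Theorem C is automatic, since $yz\le y*z\le x*z=xz$. The next two lemmas are known, at least for Weyl groups. The proof of the first follows \cite{BH21}.

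\begin{lemma}\label{l:QJ}
The relation $\preceq$ is a partial order on $\Q^J$, graded by $\ell(w)-\ell(v)$. Each open interval of length $n$ has order complex a sphere of dimension $n-2$.
\end{lemma}

\begin{proof}
Glue two copies $I^\flat$ and $I^\sharp$ of the diagram of $W$ along $J$. The resulting Coxeter group $\widetilde W$ has parabolic subgroups $W^\flat$ and $W^\sharp$, each isomorphic to $W$, with intersection $W_J$. Take $K=I^\sharp$, and send $(v,w)\in W\times W^J$ to $\sigma=w^\flat(v^\sharp)^{-1}$. Then $\sigma^K=w^\flat$ and $\sigma_K=(v^\sharp)^{-1}$.

For $x\in W^J$ and $z\in W^\sharp$, the inequality $x^\flat z\le w^\flat$ forces $z\in W_J$. So $\le^K$ restricts to the relation $\preceq$ on $W\times W^J$. If $\sigma'\le^K\sigma$, then $\sigma'^K\le w^\flat$, so the image of $W\times W^J$ is a lower order ideal. Finally, if $y\le x$ and $(y,x)\preceq(v,w)$, then $v\le yz\le xz\le w$. Thus every interval of $\Q^J$ is an entire interval of $\le^K$, and Theorem~\ref{t:dyer} applies.
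\end{proof}

\begin{lemma}\label{l:minmax}
For $y,v\in W$, the set $\{z\in W\mid y*z\ge v\}$ has the form $\{z\mid z\ge z_-\}$. For $x\in W^J$ and $w\in W$, the set $M(x,w)=\{z\in W_J\mid xz\le w\}$ is either empty or an interval $[e,z_+]$.
\end{lemma}

\begin{proof}
For the first claim, apply \eqref{e:lift} to each letter of a reduced word for $y$. For the second, use induction on $\ell(w)$, the case $w=e$ being clear. Choose $i$ with $s_iw<w$. By \eqref{e:lift}, $xz\le w$ if and only if $\min(xz,s_ixz)\le s_iw$. If $s_ix\in W^J$, this says that $M(x,w)=M(\min(x,s_ix),s_iw)$. Otherwise $s_ix=xs_j$ for some $j\in J$, by Deodhar's lemma. Then $z\in M(x,w)$ if and only if $\min(z,s_jz)\in M(x,s_iw)$. If the latter set is empty, so is the former. If it is $[e,z']$, then $M(x,w)=[e,s_j*z']$ by \eqref{e:lift}.
\end{proof}

\begin{proof}[Proof of Theorem C]
The space $\B$ is the direct limit of the compact sets $\B_n=\{u\in\B\mid\ell(\up u)\le n\}$. So the case $J=\varnothing$ follows from Theorem~\ref{t:richardson}.

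In general, let $\B(J)$ be the submonoid of $\B$ generated by the $x_j(t)$ with $j\in J$. By (L2), each $u\in\B$ is uniquely a product $pq$ with $p\in\B$, $\up p\in W^J$ and $q\in\B(J)$. Two elements have the same image under $\pi$ exactly when they have the same factor $p$. So the sets $\pi(R_{v,w})$ for $(v,w)\in\Q^J$ partition $\B^J$.

Multiplication is continuous on $\B_n\times\B_n$, because it is induced by concatenation of words. The equivalence relation on $\B_n$ is the restriction of the compact set of pairs $(pq,pq')$ with $p\in\B_n$ and $q,q'\in\B_n\cap\B(J)$. It is therefore closed, and $\B^J$ is the direct limit of the compact Hausdorff spaces $\pi(\B_n)$.

Let $(v,w)$ and $(y,x)$ lie in $\Q^J$, and let $p\in R_{y,x}$. For $q\in\B(J)$, we have $pq\in X_{v,w}$ if and only if $y*\down q\ge v$ and $x\up q\le w$. By Lemma~\ref{l:minmax}, the fiber of $\pi|_{X_{v,w}}$ over $\pi(p)$ is either empty or equal to $p\,X_{z_-,z_+}$. In the second case it is a closed ball, by Theorem~\ref{t:richardson}. If $(y,x)=(v,w)$, it is the single point $p$.

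This fiber is nonempty if and only if $v\le y*z$ and $xz\le w$ for some $z\in W_J$. Since $yz\le y*z$, and since $y*z=yz'$ for some $z'\le z$, this is equivalent to $(y,x)\preceq(v,w)$. Hence
$$\pi(X_{v,w})=\bigsqcup_{(y,x)\preceq(v,w)}\pi(R_{y,x}).$$

We show by induction on $n=\ell(w)-\ell(v)$ that this space is a closed $n$-ball with interior $\pi(R_{v,w})$. The case $n=0$ is clear. By induction, $\pi(\partial X_{v,w})$ is a regular CW complex, so it is homeomorphic to the order complex of $\{\alpha\in\Q^J\mid\alpha\prec(v,w)\}$. The link of a vertex $\alpha$ in this order complex is the join of the boundary of the cell $\alpha$ with the order complex of the open interval from $\alpha$ to $(v,w)$. By induction and Lemma~\ref{l:QJ}, this join is an $(n-2)$-sphere. So $\pi(\partial X_{v,w})$ is a closed $(n-1)$-manifold, and Corollary~\ref{c:ball} applies to $\pi|_{X_{v,w}}$.
\end{proof}

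\section{Additive monoids and the obstruction in type $H_3$}\label{s:additive}

Throughout this section $\oplus=+$.

\subsection{Braid relations from Gaussian quadrature}

Fix $m\ge2$. Consider pairs $(L,\mu)$, where $L\ge0$ and $\mu$ is a finitely supported nonnegative measure on $[0,L]$. Multiply two pairs by placing their intervals end to end. Identify two pairs if they have the same $L$ and the same moments of degrees $0,\dots,m-2$. Translation preserves the space of polynomials of degree at most $m-2$, so the product descends to the quotient. We obtain a monoid $M_m\subset\R^m$, generated by $x_i(t)=(t,0)$ and by the elements $x_j(t)$ consisting of a mass $t$ on an interval of length $0$.

\begin{lemma}\label{l:gauss}
The monoid $M_m$ is an additive Lusztig monoid for the dihedral group of order $2m$. For $m=2,3,4$ it is Lusztig's monoid of type $A_1\times A_1$, $A_2$, $B_2$, respectively, with $i$ indexing the short root in the last case.
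\end{lemma}

\begin{proof}
Properties (L1) and (L4) are clear. For (L3), take the length and the total mass. The elements with $L=0$ are $1$ and the $x_j(t)$ with $t>0$. The alternating words that contain the letter $i$, with positive parameters, correspond bijectively to the pairs $(L,\mu)$ with $L>0$ before any identification is made. If the word has $k$ letters, then $\mu$ has index $k-1$. The word ends in $j$ if and only if $\mu$ has an atom at $L$. So (L2) is Theorem~\ref{t:moments} with $n=m-2$.

Allowing all real lengths and signed measures embeds $M_m$ in a simply connected nilpotent Lie group $\R\ltimes\R^{m-1}$. Write $x_i(t)=\exp(te_i)$ and $x_j(t)=\exp(te_j)$. The Lie algebra has a basis consisting of $e_i$ and the commuting elements $(\ad e_i)^re_j$ for $0\le r\le m-2$, and $(\ad e_i)^{m-1}e_j=0$. For $m\le4$ this is the nilradical of the stated type, with its Chevalley generators.
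\end{proof}

\begin{thm}\label{t:additive}
If no three simple reflections of $W$ generate a group of type $H_3$, then $W$ has an additive Lusztig monoid.
\end{thm}

\begin{proof}
Order each pair $\{i,j\}$ with $m_{ij}<\infty$ arbitrarily, and take $U_{ij}=M_{m_{ij}}$. Consider a triple of type $A_3$ or $B_3$. By Lemma~\ref{l:gauss}, its braid relations hold in Lusztig's monoid for a split group of type $A_3$, $B_3$ or $C_3$. In that monoid $f_Q$ is injective on positive parameters when $Q$ is reduced \cite[Proposition 2.7]{Lu94}. Now apply Remark~\ref{r:test} and Proposition~\ref{p:glue}.
\end{proof}

\subsection{Nonexistence in type $H_3$}

The longest element of $H_3$ has length $15$. We will show that an additive Lusztig monoid would produce a Lie algebra of at least that dimension, contradicting the following lemma. Write $\langle a,b\rangle$ for the Lie subalgebra generated by $a$ and $b$.

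\begin{lemma}\label{l:13}
Let $\g$ be a finite-dimensional real Lie algebra generated by $a,b,c$. Suppose that $\dim\langle a,b\rangle\le5$, $\dim\langle b,c\rangle\le3$ and $\dim\langle a,c\rangle\le2$. Then $\dim\g\le13$.
\end{lemma}

\begin{proof}
Order $\Z_{\ge0}^3$ by total degree and then lexicographically, and filter $\g$ by the multidegrees of Lie monomials in $a,b,c$. The associated graded algebra has the same dimension as $\g$ and is generated by the classes of $a,b,c$. It satisfies the hypotheses, because monomials with linearly independent classes are linearly independent. So we may assume that $\g$ is multigraded. We may also assume that $a,b,c$ are nonzero, since otherwise $\dim\g\le5$.

Let $A,B,C$ be the adjoint operators of $a,b,c$. Nonzero elements of distinct multidegrees are independent, so
$$Ac=0,\qquad B^2c=0,\qquad C^2b=0.$$
In particular $A$ and $C$ commute. The part of $\langle a,b\rangle$ of total degree $4$ is spanned by $A^3b$, $B^3a$ and $BA^2b=-AB^2a$. If this part is nonzero, then the graded pieces of $\langle a,b\rangle$ have dimensions $2,1,1,1$. One of $A^2b$ and $B^2a$ must then vanish, so $A^3b$ or $B^3a$ is nonzero. This gives three cases. In each we exhibit a subspace that contains $a,b,c$ and is stable under $A,B,C$, and which therefore equals $\g$.

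\emph{Case 1: $A^3b\ne0$.} Put $b_p=A^pb$. Then $a,b_0,\dots,b_3$ is a basis of $\langle a,b\rangle$, so the $b_p$ commute and $b_4=0$. Put $d_p=[b_p,c]=A^pd_0$, and note that $Cd_p=A^pCd_0=0$. Put $h_{pq}=[b_p,d_q]$, which is symmetric in $p$ and $q$. Applying powers of $A$ to $h_{00}=0$ gives
$$h_{01}=h_{02}+h_{11}=h_{03}+3h_{12}=4h_{13}+3h_{22}=h_{23}=h_{33}=0.$$
So all the $h_{pq}$ lie in the span of $h_{11},h_{12},h_{13}$. We have $Bh_{1q}=[b_q,h_{01}]=0$. Also $Ch_{pq}=-[d_p,d_q]$ is both symmetric and antisymmetric in $p$ and $q$, so it vanishes. Hence $\g$ is spanned by the $13$ elements $a$, $c$, $b_0,\dots,b_3$, $d_0,\dots,d_3$, $h_{11},h_{12},h_{13}$.

\emph{Case 2: $B^3a\ne0$.} As in Case 1, the elements $B^pa$ commute and $B^4a=0$. The operator $D=[C,B]$ commutes with $B$ and $C$. Put $a_{pq}=B^pD^qa$. Then $Ca_{pq}=p\,a_{p-1,q+1}$, so $a_{pq}$ is a multiple of $C^qB^{p+q}a$. It follows that $a_{pq}=0$ for $p+q\ge4$. Since $A$ commutes with $C$, it also follows that $Aa_{pq}=0$. Hence $\g$ is spanned by $b$, $c$, $[b,c]$ and the ten elements $a_{pq}$ with $p+q\le3$.

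\emph{Case 3: $\langle a,b\rangle$ vanishes in degree $4$.} Then
\begin{align}
A^3B-3A^2BA+3ABA^2-BA^3&=0,\label{e:r1}\\
B^3A-3B^2AB+3BAB^2-AB^3&=0,\label{e:r2}\\
2ABAB-2BABA+B^2A^2-A^2B^2&=0.\label{e:r3}
\end{align}
Put
$$v_0=c,\quad v_1=Bv_0,\quad v_2=Av_1,\quad v_3=Av_2,\quad v_4=Bv_2,\quad v_5=Bv_3.$$
We know that $Av_0=Bv_1=0$. Applying \eqref{e:r1}--\eqref{e:r3} to $v_0$ gives $Av_3=Bv_4=Av_4=0$. Applying \eqref{e:r1} and \eqref{e:r3} to $v_1$ then gives $Av_5=Bv_5=0$. So the span of the $v_p$ is stable under $A$ and $B$, and it contains $C\langle a,b\rangle$.

Write $v_{pq}=[v_p,v_q]$. We have $v_{01}=0$, and applying $A$ twice gives $v_{02}=v_{03}=0$. Applying $B$ to these two equations gives
$$v_{12}+v_{04}=0,\qquad v_{13}+v_{05}=0.$$
Applying $A$ and $B$ to the first of these gives $v_{13}=0$ and $2v_{14}=0$. Therefore $v_{05}=0$, $Av_{04}=0$ and $Bv_{04}=v_{14}=0$. Finally, $Cv_{04}=-Cv_{12}=0$. Hence $\g$ is spanned by $\langle a,b\rangle$, the six elements $v_p$, and $v_{04}$. So $\dim\g\le12$.
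\end{proof}

To obtain a Lie algebra from a monoid we use Goldbring's solution of the local form of Hilbert's fifth problem \cite{Go}: \emph{every locally Euclidean local group is locally isomorphic to a Lie group}. The passage from a cancellative semigroup on a manifold to a local group is due to Brown and Houston \cite{BrH}, and we include the short argument.

\begin{thm}\label{t:H3}
If three simple reflections of $W$ generate a group of type $H_3$, then $W$ has no additive Lusztig monoid.
\end{thm}

\begin{proof}
Suppose that $U$ is one. Passing to a submonoid, we may assume that $W=H_3$. By Lemma~\ref{l:basic}(a) and its mirror image, $U$ is cancellative on both sides. This is where $\oplus=+$ is used.

Let $\Omega=U(w_0)$, which is a two-sided ideal of $U$. By Lemma~\ref{l:basic}(c), all reduced words for $w_0$ give $\Omega$ the same structure of a topological $15$-manifold. In the coordinates of a word beginning with $i$, left multiplication by $x_i(t)$ is a translation. Hence $(t,u)\mapsto f_Q(t)u$ is continuous on $\R_{\ge0}^{|Q|}\times\Omega$ for every word $Q$. In particular, multiplication on $\Omega$ is continuous.

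\emph{Step 1: a local group.} Fix $p\in\Omega$. By invariance of domain, left and right multiplication by $p$ are open embeddings of $\Omega$ in itself. So for $x$ and $y$ near $p$, we may define $y'$ and $x\circ y$ near $p$, continuously, by
$$py'=yp,\qquad (x\circ y)\,p=xy'.$$
Informally, $x\circ y=xp^{-1}y$. The element $p$ is an identity for $\circ$. For $z$ near $p$ we have
$$p\,(y\circ z)'\,p=yz'p=ypz''=py'z'',$$
so $(y\circ z)'p=y'z''$. Therefore
$$\big(x\circ(y\circ z)\big)p^2=xy'z''=(x\circ y)\,pz''=\big((x\circ y)\circ z\big)p^2,$$
and $\circ$ is associative near $p$. The map $(x,y)\mapsto(x,x\circ y)$ is continuous and injective, hence an open embedding. This provides a continuous inversion near $p$. Thus a neighborhood of $p$ is a locally Euclidean local group.

By Goldbring's theorem there is a local isomorphism $\eta$ from this local group to a Lie group $G$. If $u_1,u_2\in U$ and both $u_1p$ and $u_2p$ are near $p$, the definitions give $(u_1p)\circ(u_2p)=u_1u_2p$. So $t\mapsto\eta(x_i(t)p)$ is a continuous local one-parameter semigroup. It equals $\exp(te_i)$ for some $e_i$ in the Lie algebra of $G$. For each word $Q=(i_1,\dots,i_d)$ and all sufficiently small $t\in\R^d_{\ge0}$, we obtain
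\begin{equation}\label{e:gQ}
\eta(f_Q(t)p)=g_Q(t):=\exp(t_1e_{i_1})\cdots\exp(t_de_{i_d}).
\end{equation}

\emph{Step 2: dimensions.} Let $\g$ be the Lie algebra generated by the $e_i$. If $Q$ is a reduced word for $w_0$, then $g_Q$ is injective on a nonempty open subset of $\R^{15}$, by \eqref{e:gQ}. It is a smooth map into the connected Lie subgroup with Lie algebra $\g$. Hence $\dim\g\ge15$.

Now fix $i\ne j$, put $m=m_{ij}$, and let $R$ be a reduced word for the longest element of $W_{\{i,j\}}$. The images of the maps $g_Q$, for words $Q$ in $i$ and $j$ and all real parameters, cover the connected Lie subgroup with Lie algebra $\langle e_i,e_j\rangle$. By Sard's theorem, one of these maps $g_Q$ has rank $\dim\langle e_i,e_j\rangle$ at some point. Being analytic, it has this rank on a dense open set.

Fix a small $a\in\R^m_{>0}$. For $t\ge0$ we have $f_Q(t)f_R(a)=f_R(a(t))$, where $a(t)$ is continuous and $a(0)=a$, by the argument used above for $\Omega$. By \eqref{e:gQ},
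$$g_Q(t)=g_R(a(t))\,g_R(a)^{-1}\qquad\text{for all small }t\ge0.$$
So the image of the smooth map $g_R:\R^m\to G$ contains a submanifold of dimension $\dim\langle e_i,e_j\rangle$. This forces $\dim\langle e_i,e_j\rangle\le m_{ij}$.

The three numbers $m_{ij}$ are $5$, $3$ and $2$. Lemma~\ref{l:13} now gives $\dim\g\le13$, a contradiction.
\end{proof}

\begin{remark}
This proof uses (L3) and (L4) only to know that the changes of coordinates between reduced words are continuous. So in types $H_3$ and $H_4$, no continuous braid relations at all are compatible with (L2) and the law $x_i(a)x_i(b)=x_i(a+b)$.
\end{remark}

\end{document}
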